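\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\G}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\gen}[1]{\langle #1\rangle}

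\title{Open homomorphisms of Galois groups with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a number field, and let $\Sigma$ be a set of primes having positive upper density in the progression $1 \bmod N$ for every squarefree $N$. Let $L_\Sigma$ be the maximal extension of $L$ unramified outside $\Sigma$. We prove that every open homomorphism from the absolute Galois group of a finitely generated field of characteristic zero to $\Gal(L_\Sigma/L)$ is induced by a unique field embedding. The density of $\Sigma$ may be arbitrarily small. When $\Sigma$ contains all primes and the source is a number field, this is Uchida's conjecture, recently proved by OpenAI. We deduce the Hom-form of the anabelian conjecture for rings of $S$-integers with $S \supseteq \Sigma$, and Grothendieck's birational Hom-conjecture in characteristic zero.
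\end{abstract}

\maketitle

\section{Introduction}

For a field $K$ of characteristic zero, put $\G_K := \Gal(\overline K/K)$. Given a Galois extension $\Omega/L$, we say that an embedding $j:\Omega\to\overline K$ \emph{induces} the homomorphism $\vp:\G_K\to\Gal(\Omega/L)$ if
\begin{equation}\label{induces}
y\circ j=j\circ\vp(y)\qquad\text{for all } y\in\G_K.
\end{equation}
If $K$ and $L$ are finitely generated, such a $\vp$ is \emph{open}, meaning that its image is open. Uchida \cite{uchida81} conjectured the converse when $K$ and $L$ are number fields and $\Omega$ has no nontrivial abelian extension. This was proved in October 2026 \cite{openai}.

The converse can fail once ramification is restricted. For instance, let $L=\Q(\mu_3)$ and let $\Omega$ be its maximal pro-$3$ extension unramified outside $3$. Then $\Gal(\Omega/L)$ is a free pro-$3$ group of rank two (see \cite[Chapter X]{nsw}). Its automorphisms give uncountably many conjugacy classes of surjections $\G_L\to\Gal(\Omega/L)$, and at most two of these classes come from embeddings. This leads to the following problem.

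\begin{Question}\label{question}
Let $\Sigma$ be a set of prime numbers, and let $L_\Sigma$ be the maximal extension of a number field $L$ unramified at all finite primes not above $\Sigma$. For which $\Sigma$ is every open homomorphism $\G_K\to\Gal(L_\Sigma/L)$, with $K$ a number field, induced by an embedding?
\end{Question}

The analogous question for isomorphisms is raised in \cite[(12.3.4)]{nsw}. We treat $L_\Sigma$ together with a larger class of fields.

\begin{Definition}
A field $\Omega\subseteq\Qb$ is \textbf{$\Sigma$-closed} if, for each $\ell\in\Sigma$, it contains $\mu_\ell$ and every cyclic extension of degree $\ell$ of a number field $F\subseteq\Omega$ which is unramified at all finite primes not above $\Sigma$.
\end{Definition}

The field $L_\Sigma$ is $\Sigma$-closed, and so is its maximal prosolvable subextension over $L$. A field without abelian extensions is $\Sigma$-closed for every $\Sigma$. We write
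\[
\overline\delta(\Sigma):=\limsup_{x\to\infty}\frac{|\{\ell\in\Sigma:\ell\le x\}|}{\pi(x)},\qquad
\Sigma_N:=\{\ell\in\Sigma:\ \ell\equiv1\bmod N\}.
\]

\begin{Definition}
The set $\Sigma$ is \textbf{thick} if $\overline\delta(\Sigma_N)>0$ for every squarefree $N$.
\end{Definition}

Our main result answers Question \ref{question} for every thick set. For a given $K$, only one value of $N$ is needed.

\begin{Theorem}\label{main}
Let $K$ be a finitely generated field of characteristic zero, and let $k$ be the algebraic closure of $\Q$ in $K$. Let $N$ be the product of the primes dividing the degree over $\Q$ of the Galois closure of $k$. Suppose that $\overline\delta(\Sigma_N)>0$, and let $\Omega$ be a $\Sigma$-closed Galois extension of a number field $L$. Then every open homomorphism
\[
\vp:\G_K\longrightarrow\Gal(\Omega/L)
\]
is induced by a unique embedding $j:\Omega\to\overline K$.
\end{Theorem}

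The source may be replaced by any quotient of $\G_K$, so nothing is assumed about ramification on that side. In terms of schemes, the theorem reads as follows.

\begin{cor}\label{schemes}
Let $S$ be a set of finite primes of a number field $L$ containing all primes above a thick set, and put $Y:=\Spec\OO_{L,S}$. Let $X$ be a normal integral Noetherian scheme whose function field is finitely generated of characteristic zero. Then morphisms $X\to Y$ correspond bijectively to conjugacy classes of open homomorphisms $\pi_1(X)\to\pi_1(Y)$.
\end{cor}

We also obtain the Hom-form of Grothendieck's birational anabelian conjecture, as stated in \cite{st}, in characteristic zero.

\begin{cor}\label{birational}
Let $K$ and $L$ be finitely generated fields of characteristic zero. Every open homomorphism $\G_K\to\G_L$ is induced by a unique embedding $\overline L\to\overline K$.
\end{cor}

The proof uses Kummer extensions and a $p$-adic transcendence theorem to show that $\vp$ respects decomposition groups at almost every prime of $\Sigma$. It then recovers the embedding from any set of such primes of positive upper density.

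\section{Notation}

Homomorphisms of profinite groups are continuous, and $\gen y$ is the closed subgroup generated by $y$. Algebraic extensions of $\Q$ lie in a fixed $\Qb$, and $\G:=\G_\Q$. Primes of such fields are finite primes, and the letters $\ell,p,q,r,t$ denote prime numbers.

For a prime $\fP$ of $\Qb$, the decomposition and inertia groups in $\G$ are $D_\fP$ and $I_\fP$. For a prime $\fQ$ of $\Omega$, the decomposition group in $\Gal(\Omega/L)$ is $D_\fQ$. A prime $\fp$ of a number field has norm $\Nm\fp$, and has \emph{degree one} if its completion is $\Q_p$. The $\ell$-adic cyclotomic character is written $\chi_\ell$, on any Galois group where it is defined.

\section{Related results}\label{related}

We first derive the two corollaries from Theorem \ref{main}, and then compare the theorem with earlier work.

\begin{proof}[Proof of Corollary \ref{schemes}]
Let $K$ be the function field of $X$. Then $\pi_1(X)$ is a quotient of $\G_K$, and $\pi_1(Y)=\Gal(L_S/L)$, where $L_S$ is the maximal extension unramified at the finite primes outside $S$. This field is $\Sigma$-closed for a thick set $\Sigma$. A morphism $X\to Y$ is determined by the corresponding embedding $L\to K$, and it induces an open homomorphism. Uniqueness in Theorem \ref{main} shows that distinct morphisms give distinct conjugacy classes.

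Conversely, an open homomorphism $\pi_1(X)\to\pi_1(Y)$ is induced by an embedding $j:L_S\to\overline K$. By \eqref{induces}, $j(L)\subseteq K$ and $Kj(L_S)/K$ is unramified at all points of $X$ of codimension one. The elements of $j(\OO_L)$ are regular on $X$ by normality. Let $a\in\OO_L$ generate a power of a prime in $S$. For $\ell\in\Sigma$, all $\ell$-power roots of $a$ lie in $L_S$. Hence $j(a)$ has valuation zero at each point of codimension one, and is a unit on $X$. So $j$ defines a morphism $X\to Y$ which induces the given homomorphism.
\end{proof}

The second corollary also uses the relative Hom-form, which is due to Mochizuki. We state it over number fields.

\begin{Theorem}[{\cite[Theorem B]{mochizuki}}]\label{moch}
Let $K_1,K_2$ be finitely generated extensions of a number field $k$, with $k$ algebraically closed in both. Then $k$-embeddings $K_2\to K_1$ correspond bijectively to open homomorphisms $\G_{K_1}\to\G_{K_2}$ over $\G_k$, taken modulo conjugation by $\ker(\G_{K_2}\to\G_k)$.
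\end{Theorem}

\begin{proof}[Proof of Corollary \ref{birational}]
Let $\vp:\G_K\to\G_L$ be open. Apply Theorem \ref{main} to the composite $\G_K\to\G_L\to\G$, with $\Omega=\Qb$. We obtain a unique identification of the algebraic closures of $\Q$ in $\overline L$ and $\overline K$ for which $\vp$ commutes with the projections to $\G$. Then $\vp$ is an open homomorphism $\G_K\to\G_{Lk}$ over $\G_k$, and Theorem \ref{moch} shows that it is induced by an embedding.

Two embeddings inducing $\vp$ agree on $\Qb$. Given a finite extension $L'/L$, choose a finite extension $K'/K$ with $\vp(\G_{K'})\subseteq\G_{L'}$, and let $k'$ be its field of constants. Both embeddings map $L'k'$ into $K'$ and induce the same homomorphism. By Theorem \ref{moch} they agree on $L'$.
\end{proof}

For isomorphisms of absolute Galois groups, the basic results are those of Neukirch \cite{neukirch} and Uchida \cite{uchida79} for number fields, and of Pop \cite{pop} for finitely generated fields. Isomorphisms of groups with restricted ramification were studied by Ivanov \cite{ivanov,ivanov2} and Shimizu \cite{shimizu1,shimizu2}. The main result of \cite{shimizu2} assumes that the inverted primes have positive upper Dirichlet density among the primes splitting completely in any finite Galois subextension. Shimizu \cite{shimizu3} has also treated isomorphisms of maximal pro-$\mathcal C$ quotients.

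For open homomorphisms, Uchida \cite{uchida81} proved his conjecture when $K=\Q$, and Hoshi \cite{hoshi} reduced the general case to compatibility with the full cyclotomic character. OpenAI \cite{openai} proved that compatibility, and Mao \cite{mao} has since obtained a version for $m$-step solvable quotients. In all of these results on homomorphisms, the target extension may ramify at every prime. We know of no earlier case of Question \ref{question} in which $\Sigma$ omits a prime. Corollary \ref{birational} needs only the set of all primes. It therefore also follows from \cite{openai}, Theorem \ref{moch} and the short argument of Section \ref{fg}, though we have not found it recorded.

The plan of Section \ref{secondproof} is taken from \cite{openai}. In particular, the detection of characters by Frobenius averages and the uniform bound for the number of missed primes are ideas of that paper, the latter refining a Kummer argument of Uchida. However, that proof relies on Uchida's local theory, his isomorphism theorem and Hoshi's criterion, all of which concern solvably closed fields. It also chooses the auxiliary primes and the target primes by Chebotarev's theorem, whereas here both must lie in $\Sigma$. We replace these ingredients as follows.
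\begin{itemize}
\item Lemma \ref{local} gives a local theory for $\Sigma$-closed fields. It adapts Neukirch's method with Brauer groups; compare \cite{ivanov}.
\item Lemmas \ref{generic} and \ref{onto} need no isomorphism theorem and no prescribed Frobenius classes.
\item Lemma \ref{sieve} supplies auxiliary primes inside a set of positive upper density. It is a form of the Kummer sieve used by Jones \cite{jones} for local power maps.
\item Proposition \ref{first} replaces Hoshi's criterion. Shimizu \cite{shimizu1,shimizu2} also compares $\Z_r$-valued characters on a set of primes of positive density, in the case of isomorphisms and completely split primes.
\end{itemize}

\section{Examples}

Every set of upper density one is thick. So is the set of primes splitting completely in a given number field, and such sets have arbitrarily small density.

A thick set need not contain any split primes. The primes $\ell\equiv3\bmod4$ form a thick set, and none of them splits in $\Q(i)$. The primes modulo which $x^3-2$ is irreducible form a thick set, because a $3$-cycle in the Galois group of $x^3-2$ acts trivially on every abelian subfield. None of these primes has a factor of degree one in $\Q(\sqrt[3]2)$.

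If the Galois closure of $k$ has degree a power of $2$, then $N\le2$, and Theorem \ref{main} applies to every $\Sigma$ of positive upper density. The set of primes $\ell\equiv2\bmod3$ is not thick, but the theorem applies to it whenever that degree is prime to $3$.

We do not know whether $\overline\delta(\Sigma)>0$ suffices for every $K$. The congruence is used only in Step 3 of Section \ref{secondproof}. The example in the introduction, where $\Omega$ is $\{3\}$-closed, shows that the hypothesis on $\Sigma$ cannot simply be removed.

\section{Proof of main theorem}

Fix $\Sigma$, $\Omega$ and $L$ as in Theorem \ref{main}. Put $G:=\Gal(\Omega/L)$, and let $\iota:\G_L\to G$ be restriction. A $\Sigma$-closed field is closed for each subset of $\Sigma$, so we may assume that $2\notin\Sigma$. Until Section \ref{fg}, $K$ is a number field.

Call a prime number $q$ \emph{matched} by $\vp$ if there are primes $\fP$ of $\Qb$ and $\fQ$ of $\Omega$, both above $q$, with
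\[
\vp(D_\fP\cap\G_K)\subseteq D_\fQ.
\]
For number fields, the theorem is the combination of the next two statements.

\begin{proposition}\label{first}
If the primes matched by $\vp$ have positive upper density, then $\vp$ is induced by a unique embedding.
\end{proposition}

\begin{proposition}\label{second}
Under the hypotheses of Theorem \ref{main}, all but finitely many primes of $\Sigma$ are matched by $\vp$.
\end{proposition}

Sections \ref{characters} and \ref{saturation} develop tools common to both proofs. Proposition \ref{first} is proved in Section \ref{firstproof}, and Proposition \ref{second} in Sections \ref{linked}--\ref{secondproof}.

\subsection{Additive characters}\label{characters}

Fix $r\in\Sigma$. For a profinite group $P$, put
\[
\A(P):=\varinjlim_U\ \Hom(U,\Q_r)\otimes_{\Q_r}\overline{\Q}_r,
\]
where $U$ runs over the open subgroups. The transition maps are restrictions, and they are injective. The group $P$ acts by $(g\theta)(y)=\theta(g^{-1}yg)$, with open stabilizers. By restriction and corestriction, $\A(P)^U=\Hom(U,\Q_r)\otimes\overline\Q_r$. For a closed subgroup $H$, let $e_H$ be the operator of averaging over $H$, and put $e_y:=e_{\gen y}$. A homomorphism $\alpha$ from an open subgroup of $P$ to a profinite group $P'$ induces $\alpha^*:\A(P')\to\A(P)$, which is injective if $\alpha$ is open.

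For a number field $F$, put $A(F):=\A(\G)^{\G_F}$. Since $\Z_r$-extensions are unramified outside $r$, the field $\Omega$ contains all $\Z_r$-extensions of its subfields of finite degree. So $\iota^*$ identifies $\A(G)$ with the union of the $A(F)$ for $L\subseteq F\subseteq\Omega$. By class field theory, $A(F)$ is the space of linear forms on $F\otimes\overline\Q_r$ which vanish on the logarithms of the units of $F$.

If $\fP\nmid r$, then $\A(D_\fP)$ is the line spanned by an unramified character, and $D_\fP$ acts trivially on it. Writing $\theta|_\fP$ for the image of $\theta\in\A(\G)$ in this line, we have
\begin{equation}\label{localaverage}
(e_{D_\fP}\theta)|_\fP=\theta|_\fP.
\end{equation}
The same identity holds for $\theta\in\A(G)$ and primes $\fQ\nmid r$ of $\Omega$, since $D_\fQ$ is a quotient of a local Galois group.

\begin{lemma}\label{size}
Let $F$ be a totally imaginary number field.
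\begin{enumerate}
\item[(a)] If $z\in\G$ does not fix $F$ pointwise, then $z-1:A(F)\to\A(\G)$ has rank at least $[F:\Q]/4$.
\item[(b)] If $F'/F$ is cyclic, every character of $\Gal(F'/F)$ occurs in $A(F')$ with multiplicity at least $[F:\Q]/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The kernel is $A(F_0)$, where $F_0\subsetneq F$ is the subfield fixed by $z$. Put $d:=[F:\Q]-[F_0:\Q]$, so that $d\ge[F:\Q]/2$. By Dirichlet's unit theorem, $\rank\OO_F^\times-\rank\OO_{F_0}^\times\le d/2$. Hence $\dim A(F)-\dim A(F_0)\ge d/2$.

(b) The module $F'\otimes\overline\Q_r$ is a sum of $[F:\Q]$ regular representations, and $\OO_{F'}^\times\otimes\overline\Q_r$ embeds in a sum of $[F:\Q]/2$ of them.
\end{proof}

The field $\Omega$ contains $\mu_{r^\infty}$, so its large subfields of finite degree are totally imaginary. Part (a) therefore gives
\begin{equation}\label{faithful}
z\in\G,\ \ z|_\Omega\ne\mathrm{id}\quad\Longrightarrow\quad z-1\text{ has infinite rank on }\iota^*\A(G).
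\end{equation}
In particular $g-1$ has infinite rank on $\A(G)$ for every $g\ne1$ in $G$.

We need the following case of the Waldschmidt--Masser theorem; see \cite[Th\'eor\`eme 2.1.p]{waldschmidt} or \cite[Theorem 5.1]{dasgupta}.

\begin{Theorem}\label{wm}
A $d\times s$ matrix whose entries are $r$-adic logarithms of algebraic numbers, linearly independent over $\Q$, has rank at least $ds/(d+s)$.
\end{Theorem}

The next consequence is \cite[Proposition 3.2(i)]{openai}. Transcendence was applied to split primes in $\Z_r$-extensions earlier by Emsalem \cite{emsalem}.

\begin{lemma}\label{detect}
If $\theta\in A(F)$ vanishes on the decomposition groups of infinitely many primes of $F$ of degree one, then $\theta=0$.
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_d$ be the embeddings of $F$ in $\Qb\subset\overline\Q_r$. Choose $s>d(d-1)$ of the given primes $\fp_j$, with distinct residue characteristics different from $r$. Let $a_j$ generate a power of $\fp_j$. By reciprocity, the linear form attached to $\theta$ kills each vector $(\log\sigma_i(a_j))_i$.

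Since $\fp_j$ has degree one, a prime of $\Qb$ divides $\sigma_i(\fp_j)$ for at most one $i$. So the $ds$ numbers $\sigma_i(a_j)$ are multiplicatively independent. By Theorem \ref{wm}, the matrix of their logarithms has rank at least $ds/(d+s)>d-1$. Thus the linear form is zero.
\end{proof}

\subsection{Saturated homomorphisms}\label{saturation}

Let $\HH$ be the set of open homomorphisms $\alpha:\G_\alpha\to G$, where $\G_\alpha$ is an open subgroup of $\G$. The group $\G\times G$ acts on $\HH$ by
\[
((x,g)\alpha)(y):=g\,\alpha(x^{-1}yx)\,g^{-1}.
\]
We have $((x,g)\alpha)^*=x\alpha^*g^{-1}$, and $y\alpha^*=\alpha^*\alpha(y)$ for $y\in\G_\alpha$. Elements of the same orbit are called \emph{conjugate}.

\begin{lemma}\label{germs}
If $\alpha,\beta\in\HH$ differ at some $y\in\G_\alpha\cap\G_\beta$, then $\alpha^*-\beta^*$ has infinite rank.
\end{lemma}

\begin{proof}
Otherwise its kernel $W$ has finite codimension. If $\theta$ and $\beta(y)\theta$ both lie in $W$, then
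\[
\alpha^*(\alpha(y)\theta)=y\alpha^*\theta=y\beta^*\theta=\beta^*(\beta(y)\theta)=\alpha^*(\beta(y)\theta).
\]
So $\alpha(y)$ and $\beta(y)$ agree on a subspace of finite codimension in $\A(G)$, contrary to \eqref{faithful}.
\end{proof}

For $\alpha\in\HH$, the pairs $(x,g)$ with $x\alpha^*=\alpha^*g$ form a closed subgroup of $\G\times G$. It contains the graph of $\alpha$, and it meets $1\times G$ trivially by \eqref{faithful}. It is therefore the graph of an element of $\HH$ extending $\alpha$, which we call the \emph{saturation} of $\alpha$. We call $\alpha$ \emph{saturated} if it equals its saturation.

A saturated $\alpha$ is determined by $\alpha^*$, and its conjugates are saturated. By Lemma \ref{germs}, a pair $(x,g)$ lies on the graph of the saturation exactly when $(x,g)\alpha$ and $\alpha$ agree on an open subgroup. So the notion does not depend on $r$.

\begin{lemma}\label{generic}
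Let $\alpha_1,\alpha_2\in\HH$ be saturated, and either equal or not conjugate. Let $\tau\in\G$, and put $J_i:=\alpha_i(\gen\tau\cap\G_{\alpha_i})$. For every sufficiently small open normal subgroup $U$ of $G$, there are an open normal subgroup $\G_E$ of $\G$, mapped into $U$ by both $\alpha_i$, and a character $\delta:U\to\overline\Q_r^\times$ of finite order, with the following properties.
\begin{enumerate}
\item[(a)] The character $\delta$ is trivial on $J_1\cap U$ and on $J_2\cap U$.
\item[(b)] For $x\in\G$ and $h\in G$, the characters $\delta\circ((x,h^{-1})\alpha_i)$ and $\delta\circ\alpha_j$ of $\G_E$ are distinct unless
\begin{equation}\label{diagonal}
\alpha_i=\alpha_j,\qquad x\in\G_{\alpha_i},\qquad\alpha_i(x)h\in U.
\end{equation}
\item[(c)] The space $V:=\{\theta\in\A(G):u\theta=\delta(u)\theta\text{ for all }u\in U\}$ has dimension at least $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
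Consider the maps $\Phi=x\alpha_i^*h-\alpha_j^*$. Suppose first that $\alpha_i\ne\alpha_j$ or $x\notin\G_{\alpha_i}$. Then $\Phi$ has infinite rank. Indeed, otherwise Lemma \ref{germs} gives $(x,h^{-1})\alpha_i=\alpha_j$, which forces $\alpha_i=\alpha_j$ and then $x\in\G_{\alpha_i}$. These parameters $(i,j,x,h)$ form a compact set, and the restriction of $\Phi$ to a fixed finite-dimensional space is locally constant in $(x,h)$. So for all small $U$, each of these maps has rank at least $3$ on $\A(G)^U$.

For the remaining parameters, $\Phi=\alpha_i^*(\alpha_i(x)h-1)$. Take $U$ so small that its fixed field is totally imaginary of degree at least $12$. By Lemma \ref{size}(a), $\Phi$ has rank at least $3$ on $\A(G)^U$ unless $\alpha_i(x)h\in U$.

Choose any $\G_E$ as in the statement. The parameters not satisfying \eqref{diagonal} give finitely many linear maps
\[
\Phi:\Hom(U,\Q_r)\longrightarrow\Hom(\G_E,\Q_r),
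\]
all of rank at least $3$. The groups $J_i\cap U$ are procyclic, so vanishing on both is a condition of codimension at most $2$. Hence some $\theta_0\in\Hom(U,\Z_r)$ vanishes on both and is killed by none of these maps. Choose $a$ so that no $\Phi\theta_0$ is zero modulo $r^a$. Put $\delta(u):=\zeta^{\theta_0(u)}$, where $\zeta$ is a root of unity of order $r^a$. This gives (a) and (b), and (c) follows from Lemma \ref{size}(b).
\end{proof}

In this setting, let $\pi_j$ be the projector of $\A(\G)$ onto the eigenspace on which $\G_E$ acts by $\delta\circ\alpha_j$. For $\theta\in V$, the vector $x\alpha_i^*h\theta$ is an eigenvector for $\G_E$ with character $\delta\circ((x,h^{-1})\alpha_i)$. Therefore
\begin{equation}\label{projector}
\pi_j(x\alpha_i^*h\theta)=
\begin{cases}
\delta(\alpha_i(x)h)\,\alpha_i^*\theta&\text{if \eqref{diagonal} holds,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
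Put $f_i:=[\gen\tau:\gen\tau\cap\G_{\alpha_i}]$. Averaging over $x\in\gen\tau$ and using (a), we obtain
\begin{equation}\label{nonvanishing}
\pi_i(e_\tau\alpha_i^*\theta)=\frac{\alpha_i^*\theta}{f_i\,[J_iU:U]}\qquad(\theta\in V).
\end{equation}

\subsection{Proof of Proposition \ref{first}}\label{firstproof}

For $\theta\in\A(\G)$ and any $y\in\G$, put $\theta(y):=\theta(y^a)/a$, where $a\ge1$ is sufficiently divisible. Then $\theta(y)=(e_y\theta)(y)$. Suppose that $\theta\in A(E)$ with $E/\Q$ Galois. Then $e_y\theta=e_\tau\theta$ for $y\in\tau\G_E$, and $e_\tau\theta$ is a homomorphism on $\gen\tau\G_E$. Thus
\begin{equation}\label{affine}
\theta(\tau u)=\theta(\tau)+(e_\tau\theta)(u)\qquad(u\in\G_E).
\end{equation}

Let $q\ne r$ be matched, by way of $\fP$ and $\fQ$. Choose a Frobenius element $\tau\in D_\fP$, and choose $x\in\G$ such that $x^{-1}\fP$ lies above $\fQ$. For $\theta\in\A(G)$ we have
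\[
(x\iota^*\theta)(\tau)=0\ \Longrightarrow\ \theta|_\fQ=0\ \Longrightarrow\ (\vp^*\theta)(\tau)=0.
\]
So one of these two linear forms in $\theta$ is a multiple of the other, and
\begin{equation}\label{minor}
(\vp^*\theta_1)(\tau)\,(x\iota^*\theta_2)(\tau)=(\vp^*\theta_2)(\tau)\,(x\iota^*\theta_1)(\tau)
\end{equation}
for all $\theta_1,\theta_2\in\A(G)$.

Fix a finite-dimensional subspace $W\subseteq\A(G)$, and a Galois number field $E$ with $\vp^*W+\iota^*W\subseteq A(E)$. Let $Z_x$ be the set of $\tau\in\G$ satisfying \eqref{minor} for all $\theta_1,\theta_2\in W$. It is closed, is stable under conjugation by $\G_E$, and depends only on $x\G_E$. Hence the sets $Z_x$ have only finitely many conjugates in all. Their union is closed and contains a Frobenius class above each matched $q\ne r$. By Chebotarev's theorem, it has positive Haar measure. So some $Z_x\cap\tau\G_E$ has positive measure.

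The elements of $A(E)$ are linear forms on a quotient $\Z_r^d$ of $\G_E$. By \eqref{affine}, on the coset $\tau\G_E$ the relation \eqref{minor} is a polynomial equation of degree at most two on $\Z_r^d$. It holds on a set of positive measure, so it holds identically. Its quadratic part is the identity
\begin{equation}\label{quadratic}
(e_\tau\vp^*\theta_1)\,(e_\tau x\iota^*\theta_2)=(e_\tau\vp^*\theta_2)\,(e_\tau x\iota^*\theta_1)\qquad(\theta_1,\theta_2\in W)
\end{equation}
in the symmetric algebra of $\A(\G)$. For each $W$, the pairs $(\tau,x)$ satisfying \eqref{quadratic} thus form a nonempty closed set. By compactness, one pair satisfies \eqref{quadratic} for all $\theta_1,\theta_2\in\A(G)$.

Let $\alpha_1$ and $\alpha_2$ be the saturations of $\vp$ and $(x,1)\iota$, and suppose that they are not conjugate. Apply Lemma \ref{generic}, and take linearly independent $\theta_1,\theta_2\in V$. Put $a_m:=e_\tau\alpha_1^*\theta_m$ and $b_m:=e_\tau\alpha_2^*\theta_m$, so that $a_1b_2=a_2b_1$. By \eqref{nonvanishing}, $a_1,a_2$ are linearly independent, and so are $b_1,b_2$. Unique factorization shows that $a_1$ is a multiple of $b_1$. But $\pi_1a_1\ne0$ by \eqref{nonvanishing}, while $\pi_1b_1=0$ by \eqref{projector}. This is a contradiction.

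So $\vp^*=x'\iota^*g$ for some $x'\in\G$ and $g\in G$. Lifting $g$ to $\G_L$, we find $z\in\G$ with $\vp^*=z\iota^*$. Let $y\in\G_K$, and let $\tilde y\in\G_L$ lift $\vp(y)$. Then
\[
yz\iota^*=y\vp^*=\vp^*\vp(y)=z\tilde y\iota^*.
\]
By \eqref{faithful}, $yz$ and $z\tilde y$ agree on $\Omega$. Hence $z|_\Omega$ induces $\vp$. If $z'|_\Omega$ also induces $\vp$, where $z'\in\G$, then $z'\iota^*=\vp^*=z\iota^*$. So $z'|_\Omega=z|_\Omega$, again by \eqref{faithful}. \qed

\subsection{Linked primes}\label{linked}

Let $\ell\ne q$ be primes in $\Sigma$. The field $\Q(\mu_{\ell^\infty},q^{1/\ell^\infty})$ lies in $\Omega$. We say that a prime $\fP\nmid\ell$ of $\Qb$ is \emph{$\ell$-linked to $q$} if $\vp(I_\fP\cap\G_K)$ has infinite image in
\[
\Gal(\Q(\mu_{\ell^\infty},q^{1/\ell^\infty})/\Q)\simeq\Z_\ell(1)\rtimes\Z_\ell^\times.
\]
This depends only on the prime $\fp$ of $K$ below $\fP$. It is unchanged if $\vp$ is restricted to an open subgroup.

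More generally, let $F$ be a number field with $L\subseteq F\subseteq\Omega$, and let $a\in F$ be a unit outside $\Sigma$. All $\ell$-power roots of $a$ lie in $\Omega$, so there is a Kummer class $\kappa(a)\in H^1(\Gal(\Omega/F),\Z_\ell(1))$.

\begin{lemma}\label{local}
Suppose that $\fP$ is $\ell$-linked to $q$, and put $D:=D_\fP\cap\G_K$. Then:
\begin{enumerate}
\item[(a)] $\chi_\ell\circ\vp=\chi_\ell$ on $D$;
\item[(b)] $\vp(D)\subseteq D_\fQ$ for some prime $\fQ$ of $\Omega$ above $q$;
\item[(c)] $\fP$ is $\ell$-linked to no other prime of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $I:=I_\fP\cap\G_K$ and $\psi:=\chi_\ell\circ\vp$. Since $\fP\nmid\ell$, the group $\psi(I)$ is finite. So the Kummer cocycle of $q$, composed with $\vp$, is a nonzero homomorphism $I\cap\ker\psi\to\Z_\ell(1)$. It is then a multiple of the tame character. Conjugation by $d\in D$ multiplies it both by $\psi(d)$ and by $\chi_\ell(d)$. This proves (a). In particular $\psi(I)=1$.

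Put $H:=\vp(D)$ and $M:=\Omega^H$. Let $H_1$ be an open subgroup of $H$, and let $I_1$ be the inertia subgroup of its preimage in $D$. Then $\vp(I_1)$ is an extension of $\Z_\ell(1)$ by a group of order prime to $\ell$. The quotient $H_1/\vp(I_1)$ is procyclic, and its Sylow pro-$\ell$ subgroup is infinite by (a). Both groups have $\ell$-cohomological dimension one, so the Hochschild--Serre spectral sequence gives
\begin{equation}\label{corank}
H^2(H_1,\mu_{\ell^\infty})\simeq H^1(H_1/\vp(I_1),\Q_\ell/\Z_\ell)\simeq\Q_\ell/\Z_\ell.
\end{equation}

We next show that $H^2(H,\mu_{\ell^\infty})\to\Br(M)$ is injective. Let $R$ be the group of elements of $\Omega$ which are units outside $\Sigma$. Let $\mathcal I$ be the direct limit of the groups of fractional ideals prime to $\Sigma$ of the number fields in $\Omega$. The group $R$ is $\ell$-divisible. Also, $\Omega$ contains the Hilbert $\ell$-class field of each of these number fields. By the principal ideal theorem, the sequences
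\begin{gather*}
0\to\mu_{\ell^\infty}\to R\otimes\Z_{(\ell)}\to R\otimes\Q\to0,\\
0\to R\otimes\Z_{(\ell)}\to\Omega^\times\otimes\Z_{(\ell)}\to\mathcal I\otimes\Z_{(\ell)}\to0
\end{gather*}
are both exact. The module $R\otimes\Q$ has no higher cohomology. Moreover $H^1(H,\mathcal I\otimes\Z_{(\ell)})=0$, since $\mathcal I$ is a direct limit of permutation modules. Injectivity follows.

For $a\in F$ as above and $s\ge1$, view $\ell^{-s}\log\chi_\ell$ as a character with values in $\Q_\ell/\Z_\ell$, and put
\[
b_s(a):=\kappa(a)\cup\ell^{-s}\log\chi_\ell\in H^2(\Gal(\Omega/F),\mu_{\ell^\infty}).
\]
Its image in $\Br(F)$ is killed by $\ell^s$. At a prime $v\nmid\ell$, its invariant is
\begin{equation}\label{invariant}
\pm\,\ell^{-s}\,v(a)\log\Nm v.
\end{equation}
By (a), the pullback of $b_s(q)$ to $D$ is a cup product of the same kind over $K_\fp$. The first factor has nonzero valuation, since it is nonzero on $I$. So this pullback is nonzero for large $s$. Consequently $b_s(q)$ has nonzero image in $\Br(M)$ for large $s$.

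Call a prime of an algebraic extension of $\Q$ \emph{$\ell$-finite} if its local degree over $\Q$ is not divisible by $\ell^\infty$. The Brauer class of $b_s(q)$ comes from $\Br(\Q)$ and has nonzero invariants only at $q$ and $\ell$. Suppose that no prime of $M$ above $q\ell$ were $\ell$-finite. By compactness, some number field in $M$ would have all its local degrees above $q\ell$ divisible by $\ell^s$, and would split the class. So $M$ has an $\ell$-finite prime $w$ above $q$ or $\ell$.

Suppose that $w\mid\ell$, and consider
\[
\Gal(\Q(\mu_{\ell^\infty},q^{1/\ell^\infty},\ell^{1/\ell^\infty})/\Q).
\]
A decomposition group at $\ell$ in this $\ell$-adic Lie group has dimension three, because $q$ and $\ell$ are independent in the pro-$\ell$ completion of $\Q_\ell^\times$. Since $w$ is $\ell$-finite, the image of $H$ contains an open subgroup of such a decomposition group. But every $\ell$-adic Lie quotient of $D$ has dimension at most two. Hence $w\mid q$.

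Finally, let $M_1=\Omega^{H_1}$ be a finite extension of $M$. Suppose that it has two distinct $\ell$-finite primes $w_1,w_2$ above $\Sigma\setminus\{\ell\}$. Choose a number field $F$ with $L\subseteq F\subseteq M_1$ on which they induce distinct primes $v_1,v_2$. Let $a_i\in F$ generate a power of $v_i$. By \eqref{invariant}, for large $s$ the class $b_s(a_i)$ is nonzero at $w_i$ and zero at the other prime. So $b_s(a_1)$ and $b_s(a_2)$ generate a noncyclic finite subgroup of $H^2(H_1,\mu_{\ell^\infty})$, contrary to \eqref{corank}.

Every prime of $M_1$ above $w$ is $\ell$-finite. So $w$ extends uniquely to each $M_1$, and hence to a unique prime $\fQ$ of $\Omega$. This gives (b). The case $M_1=M$ gives (c).
\end{proof}

\subsection{Images of decomposition groups}

\begin{lemma}\label{onto}
Suppose that $\vp:\G_K\to G$ is saturated. Let $r\in\Sigma$, and let $U_0$ be an open normal subgroup of $G$. For all but finitely many $p$, the following holds. If $\fP\mid p$, if $\fQ\nmid r$, and if $\vp(D_\fP\cap\G_K)\subseteq D_\fQ$, then
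\[
\vp(D_\fP\cap\G_K)\,U_0=D_\fQ U_0.
\]
\end{lemma}

\begin{proof}
Suppose that there are infinitely many exceptions $(\fP_i,\fQ_i)$, where the $\fP_i$ have distinct residue characteristics different from $r$. Pass to a subsequence such that Frobenius elements $\tau_i\in D_{\fP_i}$ converge to some $\tau\in\G$. Since $G$ has countably many open subgroups, we may also assume that there is a closed subgroup $H\subseteq G$ such that, for each open normal $U$, we have $D_{\fQ_i}U=HU$ for large $i$.

For each Galois number field $E$ and all large $i$, we have $D_{\fP_i}\G_E=\gen\tau\G_E$. Put $J:=\vp(\gen\tau\cap\G_K)$. It follows that $\vp(D_{\fP_i}\cap\G_K)U=JU$ for each $U$ and all large $i$. Thus $J\subseteq H$ and $JU_0\ne HU_0$.

We claim that for $\theta\in\A(G)$,
\begin{equation}\label{kernel}
e_H\theta=0\quad\Longrightarrow\quad e_\tau\vp^*\theta=0.
\end{equation}
Indeed, for large $i$ we have $e_{D_{\fQ_i}}\theta=e_H\theta=0$. So $\theta|_{\fQ_i}=0$ by \eqref{localaverage}, and hence $(\vp^*\theta)|_{\fP_i}=0$. Choose a Galois number field $E$ with $\vp^*\theta\in A(E)$, and let $E'$ be the fixed field of $\tau$ in $E$. For large $i$, the prime of $E'$ below $\fP_i$ has degree one. Moreover, the element
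\[
e_\tau\vp^*\theta=e_{D_{\fP_i}}\vp^*\theta\in A(E')
\]
vanishes on $D_{\fP_i}$ by \eqref{localaverage}. Lemma \ref{detect} gives \eqref{kernel}.

Now apply Lemma \ref{generic} with $\alpha_1=\alpha_2=\vp$ and $U\subseteq U_0$, and take $0\ne\theta\in V$. Let $c=1$ if $\delta$ is trivial on $H\cap U$, and $c=0$ otherwise. Averaging \eqref{projector} over $x\in\gen\tau$ and $h\in H$, and using $J\subseteq H$ and \eqref{nonvanishing}, we find that
\[
\pi_1\bigl(e_\tau\vp^*(\theta-e_H\theta)\bigr)=\frac1{f_1}\left(\frac1{[JU:U]}-\frac c{[HU:U]}\right)\vp^*\theta.
\]
This is nonzero because $JU\subsetneq HU$. But $e_H$ kills $\theta-e_H\theta$, which contradicts \eqref{kernel}.
\end{proof}

\subsection{A sieve with Kummer extensions}

As in \cite{jones}, we test a power relation modulo $\ell$ at the prime divisors of $\ell-1$.

\begin{lemma}\label{sieve}
Let $p\ne q$ be primes, let $f\ge1$, and let $m\in\widehat\Z$. The primes $\ell\nmid pq$ for which $p^f=q^m$ in $\F_\ell^\times$ have density zero.
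\end{lemma}

\begin{proof}
For each odd prime $t\nmid f$, choose an integer $m_t\equiv m\bmod t$. Put $a_t:=p^fq^{-m_t}$, which is not a $t$-th power in $\Q$, and put $M_t:=\Q(\mu_t,a_t^{1/t})$. If $\ell\equiv1\bmod t$ satisfies the relation, then $a_t$ is a $t$-th power modulo $\ell$. So for any $\ell\ne t$ satisfying the relation, the Frobenius of $\ell$ in $M_t$ avoids the $t-1$ nontrivial elements of $\Gal(M_t/\Q(\mu_t))$. These form a proportion $1/t$ of $\Gal(M_t/\Q)$.

No abelian extension of $\Q$ contains a $t$-th root of $a_t$. Hence the compositum of finitely many $M_t$ has degree $\prod t(t-1)$, so these fields are linearly disjoint. By Chebotarev's theorem, the upper density in question is at most $\prod(1-1/t)$, taken over any finite set of such $t$. This product can be made arbitrarily small.
\end{proof}

\subsection{Proof of Proposition \ref{second}}\label{secondproof}

By Lemma \ref{local}(b), it is enough to prove the following: for all but finitely many $q\in\Sigma$, some prime above $q$ is $\ell$-linked to $q$ for some $\ell\in\Sigma$.

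Let $\Omega_0$ be the intersection of all $\Sigma$-closed fields. It is $\Sigma$-closed and Galois over $\Q$. Linking depends only on the composite of $\vp$ with $G\to\Gal(\Omega_0/\Q)$, which is open. It is also unchanged on passing to the saturation of that composite. This replaces $K$ by a subfield, so the prime factors of its residue degrees still divide $N$. We may therefore assume that $L=\Q$ and that $\vp:\G_K\to G$ is saturated. Put
\[
n:=[K:\Q],\qquad\psi_\ell:=\chi_\ell\circ\vp,\qquad
T_\ell:=\{q\in\Sigma\setminus\{\ell\}:\text{no prime is $\ell$-linked to $q$}\}.
\]

\medskip\noindent
\emph{Step 1. For each $q\in\Sigma$, only finitely many primes of $K$ are $\ell$-linked to $q$ for some $\ell$.}

Choose $r\in\Sigma\setminus\{q\}$. The decomposition groups at $q$ in $\Q(\mu_{r^\infty},q^{1/r^\infty})/\Q$ are nonabelian. So there is an open normal $U_0\subseteq G$ such that $D_\fQ U_0/U_0$ is noncyclic for every $\fQ\mid q$. For all but finitely many $p$, and all $\fP\mid p$, the image of $D_\fP\cap\G_K$ in $G/U_0$ is cyclic. The assertion follows from Lemmas \ref{local}(b) and \ref{onto}.

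\medskip\noindent
\emph{Step 2. Each $T_\ell$ is finite.}

The classes $\kappa(q)$, for $q\in\Sigma$, are linearly independent in $H^1(G,\Q_\ell(1))$. Since $\vp$ is open, their pullbacks are linearly independent in $H^1(\G_K,\Q_\ell(\psi_\ell))$. The character $\psi_\ell$ is unramified outside a finite set $S$ of primes of $K$, which we take to contain the primes above $\ell$. Let $q\in T_\ell$. On an inertia group outside $S$, the pullback of the Kummer cocycle of $q$ is a homomorphism to $\Z_\ell$ with finite image, so it is zero. These classes therefore come from the Galois group of the maximal extension of $K$ unramified at the finite primes outside $S$. Its first cohomology with coefficients in $\Q_\ell(\psi_\ell)$ is finite-dimensional.

\medskip\noindent
\emph{Step 3. For all but finitely many $\ell\in\Sigma_N$, the character $\varepsilon_\ell:=\psi_\ell/\chi_\ell$ has finite order.}

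For $\ell\in\Sigma_N$, call $q\ne\ell$ a \emph{nonresidue} for $\ell$ if it is not a $t$-th power modulo $\ell$ for any prime $t\mid N$. The nonresidues have density $\gamma:=\prod_{t\mid N}(1-1/t)$, and the conditions for different $\ell$ are independent. If $\Sigma$ contains only finitely many nonresidues for each of $s$ different $\ell$, then $\overline\delta(\Sigma)\le(1-\gamma)^s$. This bounds $s$. So for all but finitely many $\ell\in\Sigma_N$, the set $\Sigma$ contains infinitely many nonresidues. Fix such an $\ell$.

By Step 2, infinitely many of these nonresidues $q$ have a prime $\fp$ of $K$ which is $\ell$-linked to them. By Lemma \ref{local}(c), infinitely many distinct $\fp$ occur. Apply Lemma \ref{onto} with $r=\ell$ and $U_0=\Gal(\Omega/\Q(\mu_\ell))$. Together with Lemma \ref{local}(a),(b), it shows that for all but finitely many of these $\fp$,
\[
\gen{\Nm\fp}=\gen q\quad\text{in }\F_\ell^\times.
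\]
Write $\Nm\fp=p^f$. If a prime $t$ divided $f$, then $t$ would divide $N$ and $q$ would be a $t$-th power modulo $\ell$. So $f=1$, and infinitely many of the $\fp$ have degree one. By Lemma \ref{local}(a), the additive character $\log\varepsilon_\ell$ vanishes on their decomposition groups. By Lemma \ref{detect}, it is zero.

\medskip\noindent
\emph{Step 4. If $\varepsilon_\ell$ has finite order, then $|T_\ell|\le2n$.}

Let $K'/K$ be the cyclic extension cut out by $\varepsilon_\ell$. Restriction embeds $H^1(\G_K,\Q_\ell(\psi_\ell))$ in the $\varepsilon_\ell^{-1}$-eigenspace of $H^1(\G_{K'},\Q_\ell(1))$. As in Step 2, the classes attached to $q\in T_\ell$ vanish on the inertia groups at all primes of $K'$ not above $\ell$. By Kummer theory and the finiteness of the class group, they lie in $\OO_{K'}[1/\ell]^\times\otimes\Q_\ell$. By the unit theorem, this representation of $\Gal(K'/K)$ embeds in the permutation representation on the places above $\ell$ and $\infty$. Those places form at most $2n$ orbits, so each character occurs at most $2n$ times.

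\medskip\noindent
\emph{Step 5. Conclusion.}

Call $q\in\Sigma$ \emph{bad} if no prime above $q$ is $\ell$-linked to $q$ for any $\ell$. Let $q$ be bad, and let $\fp$ be one of the finitely many primes given by Step 1. Then $\Nm\fp=p^f$ with $p\ne q$. Fix a Frobenius element $\sigma\in\G_K$ at $\fp$. By Lemma \ref{local}(b), $\vp(\sigma)$ lies in a decomposition group above $q$. So there is one $m\in\widehat\Z$ such that
\[
\psi_\ell(\sigma)=q^m\qquad\text{for all }\ell\in\Sigma\setminus\{q\}.
\]
If $\fp$ is $\ell$-linked to $q$, then $p^f=q^m$ in $\F_\ell^\times$ by Lemma \ref{local}(a). By Lemma \ref{sieve}, this happens only for a set of $\ell$ of density zero. Taking the union over the finitely many $\fp$, we see that $q\in T_\ell$ for all $\ell\in\Sigma$ outside a set of density zero.

Suppose that there were $2n+1$ bad primes. Since $\overline\delta(\Sigma_N)>0$, we could choose $\ell\in\Sigma_N$ such that $\varepsilon_\ell$ has finite order and $T_\ell$ contains all of them. This contradicts Step 4. So at most $2n$ primes are bad. \qed

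\subsection{Finitely generated fields}\label{fg}

Theorem \ref{main} is now proved for number fields. Let $K$ be finitely generated, and put $\Delta:=\ker(\G_K\to\G_k)$. It remains to show that $\vp(\Delta)=1$. Indeed, $\vp$ then factors through an open homomorphism $\G_k\to G$, and every embedding of $\Omega$ in $\overline K$ has image in $\overline k$.

We use the following theorem of Katz and Lang \cite[Theorem 1]{katzlang}: if $X$ is a smooth geometrically connected variety over a number field $k'$, then the kernel of $\pi_1(X)^{\mathrm{ab}}\to\G_{k'}^{\mathrm{ab}}$ is finite.

Let $K'/K$ be a finite Galois extension with field of constants $k'$, and let $X/k'$ be a smooth variety with function field $K'$. Let $\eta:\G_{K'}\to\Q_r$ be a homomorphism. At a prime divisor of $X$, the inertia group is $\widehat\Z(1)$. The decomposition group acts on it through the cyclotomic character of a finitely generated field, whose $r$-adic component is nontrivial. So $\eta$ vanishes on inertia. By purity of the branch locus, $\eta$ factors through $\pi_1(X)$. By the theorem of Katz and Lang, it factors through $\G_{k'}$.

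It follows that $\Delta$ acts trivially on $\A(\G_K)$. The map $\vp^*:\A(G)\to\A(\G_K)$ is injective and equivariant, so $\vp(\Delta)$ acts trivially on $\A(G)$. By \eqref{faithful}, $\vp(\Delta)=1$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
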